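# Density of linearisable analytic circle diffeomorphisms and germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that every analytic circle diffeomorphism with irrational rotation number $\alpha$ is a limit, on a fixed complex neighbourhood of the circle, of diffeomorphisms analytically conjugate to the rotation by $\alpha$. Among holomorphic germs with multiplier $e^{2\pi i\alpha}$ we show that every conjugacy class is dense. If $\alpha$ is not a Brjuno number, these classes admit no Borel classification by the orbits of a Polish group.*

*AMS Subject Classification: 37E10, 37F50, 03E15*

## 1. Introduction.

Let $U$ be a disk centred at $0$ or an annulus $\{1/\rho<|z|<\rho\}$. The *core* of $U$ is the point $0$ in the first case and the unit circle in the second. A univalent map $f:U\to\mathbf C$ is *admissible* if it fixes $0$ with multiplier of modulus one, respectively if it restricts to an orientation-preserving diffeomorphism of the circle. It then has a rotation number $\alpha$. Two such maps are *conjugate* if they are conjugate near the core by a holomorphic change of variables preserving the core (and its orientation, for the circle). The map $f$ is *linearisable* if it is conjugate to $R_\alpha(z)=e^{2\pi i\alpha}z$.

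The irrational rotation numbers which force linearisability are known. For germs they are the Brjuno numbers $\mathcal B$, by the work of Siegel, Brjuno and Yoccoz ([Si], [Br], [Y2]). For circle diffeomorphisms they form a strictly smaller set $\mathcal H$, found by Yoccoz ([Y3]) after the work of Arnold and Herman ([Ar], [H]). For the remaining $\alpha$ one can ask whether the linearisable maps are at least dense. In the smooth category this question of Herman has a positive answer:

**Theorem (Yoccoz, [Y2]).** *For every irrational $\alpha$, the smooth conjugates of $R_\alpha$ are $C^\infty$-dense among smooth circle diffeomorphisms with rotation number $\alpha$.*

We refer to [EFK] for a survey. To our knowledge the analytic statement has remained open for every $\alpha\notin\mathcal H$, and the statement for germs for every $\alpha\notin\mathcal B$. The difficulty is to keep a domain of definition. Replacing the smooth conjugacies by analytic ones gives maps on annuli which may shrink to the circle. Moreover a non-linearisable map can have periodic orbits accumulating on the core, and the perturbation must clear a whole neighbourhood of them.

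Particular non-linearisable germs have been constructed as limits of linearisable ones on a fixed disk. Pérez-Marco did this with tube-log Riemann surfaces ([PM2], [PM3]), and Biswas used the method in [B1] to obtain a hedgehog of Hausdorff dimension 1. In that construction the linearisation domains decrease to the hedgehog, always touching the boundary of the disk. The maps themselves keep their domain, because the singularities created at each stage lie outside the disk.

In the present article we go in the opposite direction. We start from an arbitrary map, remove its nonlinearity on a thin neighbourhood of its hedgehog, and move the resulting defect out of the domain through a point where the hedgehog touches the boundary. Since the map is arbitrary, we use quasiconformal surgery, whereas [B1] uses explicit uniformisations. We can insert any map close to the rotation.

**Main Theorem.** *Let $f$ be admissible on $U$ with irrational rotation number $\alpha$. Let $U'\Subset U$ be a smaller disk or annulus of the same kind, and let $\delta>0$. There exists $\varepsilon>0$ with the following property. Every admissible $T$ with $|T-R_\alpha|<\varepsilon$ on $U$ is conjugate to a map $f_T$ which is admissible on $U'$ and satisfies $|f_T-f|<\delta$ on $U'$.*

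**Corollary 1.** *Every analytic circle diffeomorphism, and every indifferent germ, with irrational rotation number is a limit of linearisable maps with the same rotation number. It is also a limit of maps of finite order near the core. The convergence is locally uniform on any $U$ on which the map is univalent.*

In the next statement, a sequence of analytic circle diffeomorphisms converges if it converges uniformly on some annulus around the circle.

**Corollary 2.** *If $\alpha\in\mathcal B$, the linearisable maps form an open and dense subset of the analytic circle diffeomorphisms with rotation number $\alpha$. If $\alpha\notin\mathcal B$ is irrational, both this subset and its complement are dense.*

Thus the non-linearisable diffeomorphisms which exist for $\alpha\in\mathcal B-\mathcal H$ are nowhere dense.

Let $S_\alpha$ be the space of univalent maps $e^{2\pi i\alpha}z+O(z^2)$ on the unit disk, with locally uniform convergence.

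**Corollary 3.** *For every irrational $\alpha$, every conjugacy class of germs with multiplier $e^{2\pi i\alpha}$ meets $S_\alpha$ in a dense set.*

So there is no non-constant continuous conjugacy invariant on $S_\alpha$. For $\alpha\notin\mathcal B$ there are uncountably many classes ([Y2]), and a complete invariant is given in [B2] in terms of the conformal geometry of the hedgehog. One step in our proof gives a strong obstruction to any more concrete classification.

**Theorem 2.** *Let $\alpha\notin\mathcal B$ be irrational. There is a continuous family $(f_x)_{x\in[0,1]^{\mathbf N}}$ in $S_\alpha$ such that $f_x$ and $f_y$ are conjugate if and only if $x_k=y_k$ for all large $k$. Consequently conjugacy on $S_\alpha$ is not Borel reducible to the orbit relation of any Borel action of a Polish group.*

This excludes complete Borel invariants which are numbers, countable structures, or functional moduli taken up to a Lie group action, as in the Écalle–Voronin classification of parabolic germs.

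## 2. The construction.

### 2.1 General idea of the construction.

Uniformising the complement of a hedgehog $K$ turns $f$ into a circle diffeomorphism. On a suitable scale its first $Q$ iterates are almost isometries, where $Q$ is a denominator of the continued fraction of $\alpha$. We transfer this information to a whole neighbourhood of $K$. This gives a chart in which $f$ is so close to the rotation that we can interpolate between $f$ and $T$ with dilatation $1+o(1/Q)$. An orbit which enters the interpolation zone leaves the domain within $Q$ steps, so it collects a total dilatation $1+o(1)$.

The hedgehog and its circle map are due to Pérez-Marco ([PM1]). So is the use of quasi-invariant curves to force orbits out of the domain ([PM4], [PM5]). Lemma 2.1.3 is a form of the Denjoy–Yoccoz lemma ([Y1], [Y3], [PM4]). We prove the versions that we need. The averaging in Proposition 2.1.4 is Herman's ([H]), and the straightening follows Shishikura's principle ([Sh]).

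#### 2.1.1) Notation.

We lift by $z\mapsto e^{-2\pi iz}$. This changes the sign of all rotation numbers, and we rename $\alpha$ accordingly. Put

- $\Sigma=\mathbf C/\mathbf Z$ and $B_s=\{|\operatorname{Im}z|<s\}$ in the circle case, where the core is $\mathbf R/\mathbf Z$;
- $\Sigma=\mathbf C/\mathbf Z\cup\{-i\infty\}$ and $B_s=\{\operatorname{Im}z<s\}\cup\{-i\infty\}$ in the germ case, where the core is $-i\infty$.

We use the same letter for a map and for its lift to $\mathbf C$. For an admissible map, $f(z)-z$ is holomorphic on a domain of $\Sigma$ and real on the core. In the circle case all sets and maps will be symmetric under complex conjugation, and we describe only their upper halves.

After rescaling the disk if necessary, $U=B_R$ and $U'=B_{r'}$ with $r'>0$. Fix $r'<r<r_1<R$.

A continuum containing the core is *full* if its complement in $\Sigma$ has no relatively compact component. For continua in $\overline B_r$, filling in such components commutes with $f$, because $f$ is an embedding of $B_R$ which preserves the core.

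#### 2.1.2) The hedgehog and its circle map.

Let $X\subset\overline B_r$ be a full continuum containing the core, not reduced to a point, with $f(X)=X$. Let $V$ be the upper component of $\Sigma-X$, and let $\mathbf H$ be the upper half-plane. Take the conformal map $\psi:\mathbf H/\mathbf Z\to V$ for which $\psi(w)-w$ has a purely imaginary limit at $+i\infty$. The maximum principle gives
$$\operatorname{Im}\psi(w)\le\operatorname{Im}w+r.\tag{1}$$
Hence $g=\psi^{-1}f\psi$ is defined for $0<\operatorname{Im}w<r_1-r$. It commutes with $w\mapsto w+1$, its imaginary part is positive, and $\operatorname{Im}g(w)\to0$ as $\operatorname{Im}w\to0$. By reflection it extends to $|\operatorname{Im}w|<r_1-r$, with $g'>0$ on $\mathbf R$. We call this analytic circle diffeomorphism the *circle map* of $X$.

**Proposition 2.1.1 (Pérez-Marco).** *There is such a continuum $K$ which meets $\{\operatorname{Im}z=r\}$ and whose circle map has rotation number $\alpha$.*

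**Proof.** We first show that $g$ and $f$ have the same rotation number whenever $\operatorname{Im}z$ is bounded below on $V$. This hypothesis is automatic in the circle case.

Write $\psi(w)-w=\sum_{k\ge0}c_ke^{2\pi ikw}$. The set $\psi(\{0<\operatorname{Im}w<1\})$ has finite area, so $\sum k|c_k|^2<\infty$. By Cauchy–Schwarz,
$$|\psi(w)-w|=O\Big(\sqrt{\log(1/\operatorname{Im}w)}\Big)\qquad\text{as }\operatorname{Im}w\to0 .$$
Choose $A>1$ such that $|g'|\le A$ and $\operatorname{Im}g(w)\ge A^{-1}\operatorname{Im}w$ just above $\mathbf R$. For large $N$, the iterate $f^N$ is defined on the region $X\cup\psi(\{0<\operatorname{Im}w\le A^{-2N}\})$. If $\operatorname{Im}w=A^{-2N}$, then
$$|g^N(w)-g^N(\operatorname{Re}w)|\le A^{-N},\qquad \operatorname{Im}g^N(w)\ge A^{-3N}.$$
Thus $f^N(z)-z=N\beta+O(\sqrt N)$ on the boundary of the region, where $\beta$ is the rotation number of $g$. By the maximum principle the same holds on the core. So $\beta$ is the rotation number of $f$.

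Since $\alpha$ is irrational, the rotation number of $f+t$ is continuous and non-constant near $t=0$. Choose real $t_k\to0$ for which it is irrational of bounded type. Consider the points having a two-sided $(f+t_k)$-orbit in $\overline B_r$, and let $X_k$ be the component of this set containing the core. It is compact and invariant, and it is full by maximality. In the germ case it contains a neighbourhood of the core by Siegel's theorem.

By the first part, the circle map $g_k$ of $X_k$ has rotation number of bounded type. It is therefore analytically linearisable by Herman's theorem ([H]). If $X_k$ were contained in $B_r$, we could enlarge it by the image of a thin $g_k$-invariant annulus. So $X_k$ meets $\{\operatorname{Im}z=r\}$.

Pass to a subsequence for which $X_k$ has a Hausdorff limit, and let $K$ be this limit filled in. It is invariant under $f$ and meets $\{\operatorname{Im}z=r\}$. By Carathéodory's kernel theorem the uniformisations and their inverses converge. Hence $g_k$ tends to the circle map $g$ of $K$ on the lines $|\operatorname{Im}w|=(r_1-r)/2$, and so on $\mathbf R$. The rotation number of $g$ is therefore $\alpha$. $\diamondsuit$

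From now on $\psi$ and $g$ are those of $K$. The point of contact with the boundary provides exits of definite size at every height.

**Lemma 2.1.2.** *There is a path in $\mathbf H$, along which $\operatorname{Im}w$ goes from $0$ to $+\infty$, such that for each of its points $w$*
$$\psi\big(D(w,\tfrac1{16}\operatorname{Im}w)\big)\subset\{\operatorname{Im}z>r\}.$$

**Proof.** Take $z_0\in K$ with $\operatorname{Im}z_0=r$, and put $w=\psi^{-1}(z_0+it)$ for $t>0$. The lift of $\psi$ is univalent on $\mathbf H$ and omits $z_0$. Koebe's one-quarter theorem gives $|\psi'(w)|\operatorname{Im}w\le4t$.

The disk $D(z_0+it,t)$ lies in $\{\operatorname{Im}z>r\}$. By the same theorem its preimage contains the disk about $w$ of radius $t/(4|\psi'(w)|)\ge\operatorname{Im}w/16$. $\diamondsuit$

#### 2.1.3) A scale for the circle map.

Let $p/q=p_n/q_n$ and $P/Q=p_{n+1}/q_{n+1}$ be consecutive convergents of $\alpha$. We usually omit the index $n$. **All limits and symbols $o(\cdot)$ below refer to $n\to\infty$.** They are uniform in $x,x'\in\mathbf R$ and in $0\le j\le Q$.

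We use the following classical facts (see [H]).

- The map $g$ is topologically conjugate to the rotation, and $g^q-p\to\mathrm{id}$ in the $C^1$ topology.
- The first $Q$ images of the interval between $x$ and $g^q(x)-p$ have disjoint interiors modulo 1.
- The point $g^Q(x)-P$ lies between $x$ and $g^{-q}(x)+p$.
- The points $j\alpha$, $0\le j<Q$, cut $\mathbf R/\mathbf Z$ into intervals shorter than $2|q\alpha-p|$.

**Lemma 2.1.3.** *There are positive 1-periodic analytic functions $\ell=\ell_n$, with $\ell\to0$ and $\ell'\to0$ uniformly, such that:*

*(a) $\dfrac{g^j(x+\ell(x)u)-g^j(x)}{\ell(g^j(x))}\to u$, locally uniformly in $u\in\mathbf C$;*

*(b) $g^q(x)-x-p$ and $g^Q(x)-x-P$ are $o(\ell(x))$;*

*(c) for all $x,x'$ there is $j<Q$ with $g^j(x)=x'+o(\ell(x'))$ modulo 1.*

**Proof.** Put $m(x)=|g^q(x)-x-p|$ and $M=\max m$. Then $M\to0$ and $\max|m'|\to0$. Write $x_j=g^j(x)$ and $a_j=m(x)(g^j)'(x)$. Disjointness of the intervals bounds the distortion of $g^j$ on the first of them. So, with constants $C$ depending only on $g$,
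$$a_j\le C\,m(x_j)\le CM,\qquad\sum_{j<Q}a_j\le C .$$

Let $N_j=(\log(g^j)')'$. The chain rule for the Schwarzian derivative gives
$$m^2\,\big|N_j'-\tfrac12N_j^2\big|\le C\sum_{i<j}a_i^2\le CM .$$
At a maximum of $|mN_j|$ we have $mN_j'=-m'N_j$. Thus $b=\max|mN_j|$ satisfies $b^2/2\le b\max|m'|+CM$. It follows that $mN_j\to0$.

Fix $L\ge1$, let $0<|u|\le L$, and put $\delta_j=g^j(x+m(x)u)-x_j$. While $\delta_j$ is small, Taylor's formula gives
$$\frac{a_{j+1}}{\delta_{j+1}}=\frac{a_j}{\delta_j}-a_j\frac{g''(x_j)}{2g'(x_j)}+O(a_j|\delta_j|).$$
Summing, we get
$$\frac{a_j}{\delta_j}=\frac1u-\frac12m(x)N_j(x)+O\Big(\sum_{i<j}a_i|\delta_i|\Big).$$
If $|\delta_i|\le2La_i$ for all $i<j$, the last term is $O(LM)$, and so $|\delta_j|\le2La_j$ for large $n$. By induction all the iterates are defined and $\delta_j/a_j\to u$ uniformly on $|u|\le L$.

For one of the values $u=\pm1$ we have $x+m(x)u=g^q(x)-p$, and then $|\delta_j|=m(x_j)$. Hence $a_j/m(x_j)\to1$. This proves (a) with $m$ in place of $\ell$.

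Choose $L_n\to\infty$ so slowly that this convergence is uniform on $|u|\le L_n^2$ and that $L_n(M+\max|m'|)\to0$. Then $\ell=L_nm$ satisfies (a). For large $n$ the quantities in (b) have modulus at most $2m(x)$, which proves (b). Finally, the first $Q$ points of any orbit meet, modulo 1, the interval between $x'$ and $g^{2q}(x')-2p$. Its length is at most $3m(x')$, which proves (c). $\diamondsuit$

#### 2.1.4) An almost linearising chart.

Given numbers $y$ and $\sigma>0$, put $W(s)=B_{y+s\sigma}$. The *level* of a point $\zeta$ is $(\operatorname{Im}\zeta-y)/\sigma$, with $|\operatorname{Im}\zeta|$ in place of $\operatorname{Im}\zeta$ in the circle case. Thus $W(s)$ consists of the points of level less than $s$.

**Proposition 2.1.4.** *For large $n$ there are $y=y_n$ and $\sigma=\sigma_n\to0$, with $W(5)\subset B_{r_1}$, and a univalent map $\Lambda:W(5)\to B_{r_1}$ preserving the core, such that:*

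*(i) $K\subset\Lambda(W(1))$, and every neighbourhood of $K$ contains $\Lambda(W(5))$ for large $n$;*

*(ii) $G=\Lambda^{-1}f\Lambda$ is defined on $W(4)$, and $G(\zeta)=\zeta+\alpha+o(\sigma/Q)$ uniformly there;*

*(iii) $q\alpha-p=o(\sigma)$;*

*(iv) uniformly in $s\in[1,3]$, there is a point $\zeta_s$ of level $s+o(1)$ such that $\Lambda(D(\zeta_s,\sigma/20))$ is disjoint from $\overline B_r$.*

**Proof.** *Step 1: a neighbourhood of $K$.* Put $\eta(w)=\operatorname{Im}w/\ell(\operatorname{Re}w)$. Since $\ell'\to0$, we have $\eta(x+\ell(x)u)\to\operatorname{Im}u$ locally uniformly. By Lemma 2.1.3(a) there are positive $\epsilon_n\to0$ with
$$|\eta(g^j(w))-\eta(w)|\le\epsilon_n\qquad\text{for }0\le\eta(w)\le7,\ 0\le j\le Q.\tag{2}$$

Let $\Omega(s)=K\cup\psi(\{0<\eta<s\})$, together with its mirror image in the circle case. This is an open disk or annulus with analytic boundary. The sets $\Omega(7)$ shrink to $K$ as $n\to\infty$, and by (1) they lie in $B_{r_1}$.

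Take a conformal map $\varphi:\Omega(7)\to B_h$ which preserves the core and whose lift commutes with $z\mapsto z+1$. In the circle case $\varphi$ is symmetric, and $h\le r_1$ by comparison of moduli. In the germ case we choose $h=r_1$. The function $v=h-\operatorname{Im}\varphi$ is positive and harmonic, and it vanishes on the upper boundary. Define
$$\sigma=\max\{v(\psi(w)):\eta(w)=6\},\qquad y=h-7\sigma .$$

*Step 2: $v$ is almost invariant.* By the maximum principle, $v\circ\psi\le\sigma$ on $\{6\le\eta\le7\}$. Use the coordinate $w=x+\ell(x)u$ on the part of this annulus where $|\operatorname{Re}u|\le1$. Put $t=7+o(1)-\operatorname{Im}u$, choosing the constant $o(1)$ so that $t\ge0$ on this part.

The harmonic function $3t-t^2+(\operatorname{Re}u)^2$ is non-negative on the top side and at least $1$ on the other three sides. It therefore dominates $v\circ\psi/\sigma$. Evaluating at $\operatorname{Re}u=0$ gives
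$$v(\psi(w))\le\sigma\big(3(7-\eta(w))+o(1)\big)\qquad\text{for }6\le\eta(w)\le7.\tag{3}$$

By (2), $f^j$ maps the closure of $\Omega(7-2\epsilon_n)$ into $\Omega(7)$. The function $v\circ f^j-v$ is harmonic on $\Omega(7-2\epsilon_n)$. It is odd under reflection in the circle case, and regular at $-i\infty$ in the germ case. By (2) and (3) it is $o(\sigma)$ on the boundary. Hence
$$v\circ f^j-v=o(\sigma)\qquad\text{on }\Omega(7-2\epsilon_n).\tag{4}$$

*Step 3: $v$ is almost linear.* Consider the functions
$$v_x(u)=\sigma^{-1}\,v\big(\psi(x+\ell(x)u)\big).$$
They are positive and harmonic on domains which eventually contain any compact subset of the strip $S=\{0<\operatorname{Im}u<7\}$. They satisfy $v_x(6i)\le1$. By Harnack's inequality they are locally bounded and equicontinuous on $S$, uniformly in $x$ and $n$.

By (4) and Lemma 2.1.3(a), $v_{g^j(x)}-v_x\to0$ locally uniformly on $S$. Lemma 2.1.3(c) then gives $v_{x'}-v_x\to0$, uniformly in $x$ and $x'$.

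Taking $x'=x+t\ell(x)$ for fixed real $t$ shows that every limit function is invariant under real translations. It is therefore an affine function of $\operatorname{Im}u$. Taking for $x'$ a point where the maximum defining $\sigma$ is attained shows that it equals $1$ at $6i$. By (3) it tends to $0$ at the top of $S$. So $v_x(u)\to7-\operatorname{Im}u$.

For $\Phi=\varphi\circ\psi$ this means that, locally uniformly on $S$,
$$\frac{\operatorname{Im}\Phi(x+\ell(x)u)-y}{\sigma}\to\operatorname{Im}u,\qquad\frac{\ell(x)}{\sigma}\,\Phi'(x+\ell(x)u)\to1.\tag{5}$$
In particular, for fixed $0<s<7$ the boundary of $\varphi(\Omega(s))$ lies at level $s+o(1)$. Integrating $\Phi'$ once around the curve $\eta=1$ gives $1=\sigma(1+o(1))\int_0^1dx/\ell(x)$. Hence $\sigma\to0$.

*Step 4: averaging.* Let $F=\varphi f\varphi^{-1}$. The iterates $F^j$, $j\le Q$, are defined near $\overline{W(6)}$. On the upper boundary of $W(6)$ we have $F^j=\Phi g^j\Phi^{-1}$. There (5) and Lemma 2.1.3(a),(b) give
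$$(F^j)'=1+o(1),\qquad F^q-\mathrm{id}-p=o(\sigma),\qquad F^Q-\mathrm{id}-P=o(\sigma).\tag{6}$$
By the maximum principle these estimates hold on all of $W(6)$. The last two functions take the values $q\alpha-p$ and $Q\alpha-P$ somewhere on the core. So both numbers are $o(\sigma)$, which proves (iii).

Put
$$H=\frac1Q\sum_{j=0}^{Q-1}(F^j-j\alpha).$$
By (6), $H'=1+o(1)$ on the lift of $W(6)$, which is convex. So $H$ is univalent there. It commutes with the unit translation, and hence it is univalent on $W(6)$. By (4) it changes levels by $o(1)$, so its image contains $W(5)$. Define $\Lambda=(H\circ\varphi)^{-1}$ on $W(5)$.

Property (i) follows from $K\subset\Omega(1/2)$ and $\Lambda(W(5))\subset\Omega(7)$. Property (ii) follows from
$$H\circ F-H=\frac{F^Q-\mathrm{id}}{Q}=\alpha+o(\sigma/Q).$$
For (iv), take a point $w$ with $\eta(w)=s$ on the path of Lemma 2.1.2, and put $\zeta_s=H(\Phi(w))$. The disk about $w$ of radius $\ell(\operatorname{Re}w)/16$ is sent by $\psi$ outside $\overline B_r$. By (5), its image under $H\circ\Phi$ contains $D(\zeta_s,\sigma/20)$ for large $n$. $\diamondsuit$

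#### 2.1.5) Orbits leave the domain.

**Lemma 2.1.5.** *Let $\tilde G=\tilde G_n$ be any maps on $W(4)$ with $\tilde G(\zeta)=\zeta+\alpha+o(\sigma/Q)$ uniformly. For large $n$:*

*(a) if $\zeta$ has level in $[1,3]$, then $\Lambda(\tilde G^j(\zeta))\notin\overline B_r$ for some $0\le j<Q$;*

*(b) a $\tilde G$-orbit starting in $W(1)$ cannot reach level $2$ before its image under $\Lambda$ has left $\overline B_r$.*

**Proof.** Let $\zeta$ have level $s\in[1,3]$. Then $\tilde G^j(\zeta)=\zeta+j\alpha+o(\sigma)$ for $j\le Q$. By Proposition 2.1.4(iii) the points $j\alpha$, $0\le j<Q$, are $o(\sigma)$-dense in $\mathbf R/\mathbf Z$. So one of the iterates lies in $D(\zeta_s,\sigma/20)$ or in its mirror image. This proves (a).

On an orbit starting in $W(1)$, the first point of level at least $1$ has level $1+o(1)$. So do the next $Q$ points, and (a) gives (b). $\diamondsuit$

### 2.2 Replacing the dynamics near the hedgehog.

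**Proof of Main Theorem.** Let $T$ be admissible with
$$|T(\zeta)-\zeta-\alpha|\le\frac{\sigma}{nQ}\qquad\text{on }B_{r_1}.\tag{7}$$
For fixed $n$, this holds for a suitable lift of every $T$ close enough to $R_\alpha$ on $U$. It therefore suffices to construct maps $f_T$ which tend to $f$ on $U'$ as $n\to\infty$, uniformly in $T$ satisfying (7).

*Interpolation.* Let $\chi$ be a smooth function of the level, with values in $[0,1]$, equal to $1$ on $W(2)$ and to $0$ outside $W(3)$, and with $|\nabla\chi|\le2/\sigma$. On $W(4)$ put
$$\tilde G=\chi T+(1-\chi)G .$$
Then $\tilde G-\mathrm{id}-\alpha=o(\sigma/Q)$. By Cauchy's estimates the differential of $\tilde G-\mathrm{id}$ is $o(1/Q)$ on $W(7/2)$. So $\tilde G$ is a $(1+o(1/Q))$-quasiconformal embedding of $W(7/2)$. It agrees with $G$ outside $W(3)$, and hence has the same image as $G$.

Define $\tilde f=\Lambda\tilde G\Lambda^{-1}$ on $\Lambda(W(7/2))$, and $\tilde f=f$ elsewhere in $B_{r_1}$. This is a smooth $(1+o(1/Q))$-quasiconformal embedding. It is holomorphic outside
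$$Z=\Lambda\big(\overline{W(3)}-W(2)\big).$$

For $\zeta\in W(4)$, the map $\Lambda$ embeds $D(\zeta,\sigma)$ in the cylinder, which contains no embedded round disk of radius greater than $1/2$. Koebe's theorem gives $|\Lambda'(\zeta)|\le2/\sigma$. Hence $\tilde f-f\to0$ uniformly.

*An invariant Beltrami form.* Let $k(z)$ be the least $k\ge0$ with $\tilde f^k(z)\notin B_r$, and put $k(z)=\infty$ if there is none. When $0<k(z)<\infty$, let $\mu(z)$ be the Beltrami coefficient of $\tilde f^{k(z)}$ at $z$. Otherwise put $\mu(z)=0$. This defines a measurable Beltrami form, symmetric in the circle case.

By Lemma 2.1.5(a), an orbit visits $Z$ at most $Q$ times before leaving $B_r$. The dilatation of $\mu$ is therefore at most
$$(1+o(1/Q))^Q=1+o(1).$$

We have $\tilde f^*\mu=\mu$ on $B_r$. When $k(z)$ is finite this holds because $k(z)=k(\tilde f(z))+1$. When $k(z)$ is infinite the orbit never meets $Z$, so $\tilde f$ is holomorphic near $z$ and both sides vanish. Finally, Lemma 2.1.5(b) shows that $\mu=0$ on $\Lambda(W(1))$.

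*Straightening.* Return to the Riemann sphere. Let $\Xi$ be the quasiconformal homeomorphism with Beltrami form $\mu$ which fixes $0,1,\infty$ ([Ah]). In the circle case it commutes with reflection in the unit circle. Its dilatation tends to $1$, so $\Xi$ and $\Xi^{-1}$ tend uniformly to the identity. The map
$$f_T=\Xi\circ\tilde f\circ\Xi^{-1}$$
is holomorphic and injective on $\Xi(B_r)$. This set contains $\overline{U'}$ for large $n$, and $f_T\to f$ uniformly on $U'$.

On $W(1)$ we have $\tilde G=T$, and $\Xi\circ\Lambda$ is conformal there and preserves the core. So $\Xi\circ\Lambda$ conjugates $T$ to $f_T$ near the core. In particular $f_T$ is admissible. $\diamondsuit$

**Proof of Corollary 1.** Take $T=R_\alpha$, or $T=R_\beta$ with $\beta$ rational and close to $\alpha$. Let $U'$ increase to $U$ and let $\delta$ tend to $0$. $\diamondsuit$

**Proof of Corollary 2.** We use the local conjugacy theorem of Yoccoz ([Y3], see also [R]). On any annulus $U$, it states the following. If $\alpha\in\mathcal B$, every admissible map with rotation number $\alpha$ close enough to $R_\alpha$ is linearisable. If $\alpha\notin\mathcal B$, there are non-linearisable admissible maps with rotation number $\alpha$ arbitrarily close to $R_\alpha$.

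Suppose that $f_k\to hR_\alpha h^{-1}$, with $h$ an analytic diffeomorphism. Then $h^{-1}f_kh\to R_\alpha$ on some annulus, so the first statement gives openness for $\alpha\in\mathcal B$. For $\alpha\notin\mathcal B$, take for $T$ in the Main Theorem the maps given by the second statement. Density of the linearisable maps is Corollary 1. $\diamondsuit$

**Proof of Corollary 3.** Let $f\in S_\alpha$, and let $T$ be a germ with the same multiplier. The conjugates $T(sz)/s$ tend to $R_\alpha$ on the unit disk as $s\to0$. So for any $\rho<1$ there is a univalent $f_T$ on $\{|z|<\rho\}$, conjugate to $T$ and as close to $f$ as we wish. The map $f_T(\rho z)/\rho$ lies in $S_\alpha$. Letting $\rho\to1$ proves the claim. $\diamondsuit$

### 2.3 A family of conjugacy classes.

We vary the multipliers of small cycles. Lemma 2.1.5 will show that varying finitely many of them does not change the conjugacy class of the germ.

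**Proof of Theorem 2.** Since $\alpha\notin\mathcal B$, every neighbourhood of $0$ contains a non-zero periodic orbit of $e^{-2\pi i\alpha}z+z^2$ (Yoccoz, [Y2]). These orbits are repelling, because a quadratic polynomial has at most one non-repelling cycle in $\mathbf C$ ([DH], [Sh]).

Let $f$ be the inverse branch fixing $0$. It is univalent on $\{|z|<1/4\}$ and has multiplier $e^{2\pi i\alpha}$. It has only finitely many cycles of each period. Hence it has attracting cycles $C_k\to0$ in $D=\{|z|<1/8\}$ with distinct periods $\pi_k$. Let $\nu_k$ be their multipliers.

Let $A_k$ be the set of points whose forward orbit stays in $D$ and converges to $C_k$. The sets $A_k$ are open and pairwise disjoint. For $z\in D$, we have $z\in A_k$ if and only if $f(z)\in A_k$.

We claim that each $A_k$ misses a neighbourhood of $0$. Apply section 2.1 with $D$ in the role of $B_r$. By Proposition 2.1.4(i),(ii) and Cauchy's estimates, a non-zero cycle contained in $K$ has multiplier $1+o(1)$, and so multiplier $1$. Thus $C_k$ is disjoint from the invariant set $K$. For large $n$ it is then disjoint from the closure of $\Lambda(W(5))$.

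By Lemma 2.1.5(b) with $\tilde G=G$, an orbit which starts in $\Lambda(W(1))$ and stays in $D$ remains in $\Lambda(W(2))$. It cannot converge to $C_k$. This proves the claim.

Let $\xi$ be a linearising coordinate for $f^{\pi_k}$ at a point of $C_k$. For $t\in[0,1]$, the Beltrami form of $\xi|\xi|^t$ is invariant under $\xi\mapsto\nu_k\xi$ and has dilatation at most $2$. Pull it back to an $f$-invariant form $\mu_{k,t}$ on $A_k$. Straightening this form changes the multiplier of $C_k$ to $\nu_k|\nu_k|^t$.

Choose a non-degenerate closed interval $J_k\subset[0,1]$ on which this number is never the multiplier of a cycle of $f$ of period $\pi_k$. For $x\in\prod J_k$, let $\mu_x=\mu_{k,x_k}$ on $A_k$, and let $\mu_x=0$ elsewhere. Let $\Xi_x$ straighten $\mu_x$ and fix $0,1,\infty$. Put $f_x=\Xi_xf\Xi_x^{-1}$.

The normalised $2$-quasiconformal maps form a compact family, so the maps $f_x$ are univalent on a common disk. Coordinatewise convergence of $x$ gives pointwise convergence of $\mu_x$, so $x\mapsto f_x$ is continuous.

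By the claim, a form supported on finitely many $A_k$ vanishes near $0$, and straightening it preserves the multiplier at $0$. Passing to the limit gives $f_x'(0)=e^{2\pi i\alpha}$. After a common rescaling the family lies in $S_\alpha$.

If $x_k=y_k$ for all large $k$, the claim gives $\mu_x=\mu_y$ near $0$. Then $\Xi_y\Xi_x^{-1}$ is a holomorphic conjugacy near $0$.

Conversely, suppose that $f_x$ and $f_y$ are conjugate. For large $k$ the conjugacy takes $\Xi_x(C_k)$ to a cycle $\Xi_y(C)$ with multiplier $\nu_k|\nu_k|^{x_k}$, where $C\subset D$ is an attracting cycle of $f$ of period $\pi_k$. If $C\ne C_k$, then $C$ is none of the chosen cycles, and $\mu_y$ vanishes near it. Its multiplier is then unchanged, contrary to the choice of $J_k$. So $C=C_k$, and comparing multipliers gives $x_k=y_k$.

Identifying each $J_k$ with $[0,1]$ gives the required family. The relation of eventual equality on $[0,1]^{\mathbf N}$ is known as $E_1$. Kechris and Louveau ([KL]) proved that $E_1$ is not Borel reducible to the orbit relation of any Borel action of a Polish group. This gives the last assertion. $\diamondsuit$

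## 3. Remarks.

1. For germs, univalence on the domain of approximation cannot be dropped. On a large disk, every small perturbation of $e^{2\pi i\alpha}z+z^2$ has a quadratic-like restriction. If the perturbation keeps the multiplier at $0$ and $\alpha\notin\mathcal B$, it is non-linearisable by the straightening theorem ([DH]) and [Y2].

2. Irrationality cannot be dropped either. If $\alpha=p/q$ and $f^q\ne\mathrm{id}$, then no map close to $f$ is conjugate to $R_\alpha$.

3. The iterates of a non-linearisable germ from [B1] have a dense set of rotation numbers, and rescaling brings each of them close to a rotation. By the Main Theorem, every irrationally indifferent germ is a limit, on a fixed disk, of conjugates of these iterates.

4. The germs of [B1] come in commuting families. Our surgery treats one map at a time. It does not decide whether every commuting family is a limit of simultaneously linearisable ones.
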